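# Convergence of Gromov–Witten potentials, absolute and logarithmic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the descendant Gromov–Witten invariants of every smooth projective variety, and the logarithmic invariants of every simple normal crossings pair. The bound is exponential in the degree and has the optimal factorial growth in the genus. Consequently the big quantum cohomology of every smooth projective variety converges. The genus $g$ potentials converge on a common domain, where they are bounded by $(2g)!$ times an exponential.

## 1. Results

Let $X$ be a smooth connected complex projective variety and $D=D_1+\dots+D_\ell$ a simple normal crossings divisor. We allow $\ell=0$, which gives ordinary Gromov–Witten theory. For $c\in\mathbb N^\ell$ put $D_c=\bigcap_{c_\mu>0}D_\mu$, the empty intersection being $X$.

Let $\mathcal K$ be the stack of stable logarithmic maps [Ch, AC, GS] of genus $g$ and class $\beta$, with markings $p_1,\dots,p_n$ of contact orders $\mathbf c=(c_1,\dots,c_n)$. Thus $\sum_i c_{i\mu}=D_\mu\cdot\beta$. For $\gamma_i\in H^*(D_{c_i},\mathbb C)$ put
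$$\langle\tau_{a_1}\gamma_1\cdots\tau_{a_n}\gamma_n\rangle_{g,\mathbf c,\beta}=\int_{[\mathcal K]^{\rm vir}}\prod_i\psi_i^{a_i}\,{\rm ev}_i^*\gamma_i .$$
These are the invariants that Abramovich, Chen, Gillam and Marcus [ACGM] define using their evaluation stack $\wedge X$. Indeed, its part of contact order $c$ is a vector bundle over $D_c\times B\mathbb G_m$, and the generator of $H^*(B\mathbb G_m)$ pulls back to $\pm\psi_i$.

Fix an ample class $H$ and norms on the finitely many spaces $H^*(D_c,\mathbb C)$. Write $d=H\cdot\beta$.

**Theorem A.** *There is a constant $R$, depending only on $X,D,H$ and the norms, such that for all $g,n,\beta,\mathbf c,a_i,\gamma_i$,*
$$\big|\langle\tau_{a_1}\gamma_1\cdots\tau_{a_n}\gamma_n\rangle_{g,\mathbf c,\beta}\big|\le R^{\,g+n+d}\,\frac{(2g+n)!}{a_1!\cdots a_n!}\,\prod_i\|\gamma_i\| .$$

The insertions may be odd or transcendental. The form of the bound cannot be improved in general. For a point, $\langle\tau_{3g-2}\rangle_g=1/(24^gg!)$ and $\langle\prod\tau_{a_i}\rangle_0=(n-3)!/\prod a_i!$. For $\mathbb P^1$, $\langle\tau_{2d-2}\,{\rm pt}\rangle_{0,d}=1/d!^2$.

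For $t_{c,a}\in H^*(D_c,\mathbb C)$, define
$$F_g(Q,t)=\sum_{\beta,\,n,\,c_i,\,a_i}\frac{Q^\beta}{n!}\langle\tau_{a_1}t_{c_1,a_1}\cdots\tau_{a_n}t_{c_n,a_n}\rangle_{g,\mathbf c,\beta}.$$
For odd variables, absolute convergence refers to the coefficients in a basis.

**Corollary B.** *There are $\epsilon,R_1>0$, independent of $g$, such that every $F_g$ converges absolutely and satisfies $|F_g|\le R_1^{g+1}(2g)!$ on the domain*
$$|Q^\beta|\le\epsilon^{H\cdot\beta}\ \ (\beta\text{ effective}),\qquad \sup_c\sum_a\|t_{c,a}\|/a!\le\epsilon .$$
*In particular, the big quantum cohomology of every smooth projective variety converges near the large radius limit. The Borel transform $\sum_g F_g\,u^{2g}/(2g)!$ of the genus expansion has positive radius of convergence.*

*Proof.* The number of effective classes of degree $d$ is bounded by a polynomial in $d$. Given $\beta$ and $n$, there are at most $\prod_\mu2^{D_\mu\cdot\beta+n}$ choices of $\mathbf c$. Also $(2g+n)!\le2^{2g+n}(2g)!\,n!$. Now sum the bounds of Theorem A. ∎

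### Previous results

Convergence is a conjecture going back to Kontsevich and Manin [KM, §4.3]; see also [CK, Conjecture 8.1.2]. Zinger [Z1, Conjecture 1] conjectured the bound $C_g^{\,d+n}\,n!/\prod a_i!$ for compact symplectic manifolds. Theorem A proves his conjecture for all projective manifolds. We do not treat non-algebraic targets.

The known cases concern special varieties.

- Zinger proved his bound for complete intersections in genus zero with hyperplane insertions [Z1], and for projective space in all genera [Z2].
- Quantum cohomology converges for toric varieties [I1] and flag varieties [LLYZ].
- Iritani [I2] proved convergence in each genus when a torus acts with isolated fixed points and one-dimensional orbits. He credits a different proof in genus zero to Milanov.
- Coates and Iritani [CI] deduced convergence in all genera from genus zero convergence and semisimplicity.

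For arbitrary $X$, the best result was McLean's [Mc]. It bounds primary genus zero invariants by $n!\,(C(d+1))!$, which does not give convergence. In the logarithmic theory, Simms [Si] bounded genus zero invariants of projective space with its toric boundary.

### Method

We place the normal cone defining the virtual class in a vector bundle with nef dual. This bounds the invariant by a sum of nonnegative intersection numbers, which are monotone under birational comparisons. We then add $m=O(g+n+d)$ marked points and describe a stable map by the values of its coordinates at them. The equations have bounded degree, so a Bézout inequality gives a bound by $\psi$-integrals on $\overline M_{g,n+m}$, of size $(2g+n+m)!$. Relabelling the added points lets us divide by $m!$.

Segre classes of normal cones and auxiliary points on divisors also appear in [Mc]. The monotonicity of Chern classes in Lemma 2.1 and the chart of §4 are what avoid a factorial in $d$.

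Constants implied by $O(\cdot)$ in degree, genus and dimension estimates depend only on $X,D,H$, the norms and the choices in §3.1. A line bundle and its first Chern class share a symbol.

## 2. Inequalities for nef bundles

In this section stacks are proper and Deligne–Mumford. An integral one has a generically finite cover by a smooth projective variety, so positivity statements reduce to that case.

Call a vector bundle *antinef* if its dual is nef. Extensions of nef bundles are nef. For a closed cone $\mathsf C\subset E$, let $\widehat{\mathsf C}\subset\mathbb P(E\oplus\mathcal O)$ be its completion in the bundle of lines, and let $\xi=\mathcal O(1)$. The Segre class $s(\mathsf C)$ is the pushforward of $(1-\xi)^{-1}[\widehat{\mathsf C}]$, and $s(E)=c(E)^{-1}$ [Fu, §4.1]. If $E$ is antinef, then $\xi$ is nef.

A *positive class* is a polynomial with nonnegative coefficients in classes $c_k(P)$ and $s_k(P^\vee)$, for various nef bundles $P$. For cycle classes write
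$$\alpha\preceq\alpha'\quad\text{if}\quad\int\Theta\cap\alpha\le\int\Theta\cap\alpha'\ \text{ for every positive class }\Theta .$$
This relation holds dimension by dimension. It is preserved by proper pushforward and by multiplication by positive classes.

The Fulton–Lazarsfeld theorem [FL; La, §8.2] says that a cone in a nef bundle $P$, of dimension ${\rm rk}\,P$, meets the zero section with nonnegative degree. It follows that
$$0\preceq0_P^![\mathsf C]\quad\text{for every cone $\mathsf C$ in a nef bundle $P$.}\tag{2.1}$$
Indeed, $s_k(P'^\vee)$ is the pushforward of a power of a nef divisor on a projective bundle. Likewise $c_k(P')$ is the pushforward of the top Chern class of $P'\boxtimes\mathcal O(1)$ from a product with $\mathbb P^{{\rm rk}P'-k}$. Pull back the cone and add these nef bundles to $P$ as summands.

In particular, effective cycles and Segre classes of cones in antinef bundles are $\succeq0$.

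**Lemma 2.1 (monotonicity).** *Let $W$ be integral.*

*(a) If $\xi,\xi'$ are nef and $\xi'-\xi$ is effective plus nef, then $\xi^k[W]\preceq\xi'^k[W]$.*

*(b) If a morphism $E_1\to E_2$ of antinef bundles maps an integral cone $\mathsf C_1$ dominantly to an integral cone $\mathsf C_2$, then $s(\mathsf C_2)\preceq s(\mathsf C_1)$.*

*(c) If $P$ is nef, the $N_j$ are nef line bundles, and $P\to\bigoplus N_j$ is generically injective, then*
$$c(P)[W]\preceq\prod_j(1+N_j)[W],\qquad s(P^\vee)[W]\preceq\prod_j(1-N_j)^{-1}[W].$$

*Proof.* (a) Factor $\xi'^k-\xi^k$.

(b) Let $\Gamma$ be the closure of the graph of $\widehat{\mathsf C}_1\dashrightarrow\widehat{\mathsf C}_2$, and let $k$ be the relative dimension. On $\Gamma$ the class $\xi_1-\xi_2$ is effective, so $\xi_1^k\xi_2^j[\Gamma]\preceq\xi_1^{k+j}[\Gamma]$. A general fibre of $\Gamma\to\widehat{\mathsf C}_2$ lies in a projective space, so $\xi_1^k$ has degree at least $1$ on it. Push forward and sum over $j$.

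(c) The second inequality is (b) for the dual map. For the first, discard summands to get a generic isomorphism $\phi:P\to P'$, where $P'$ is a sum of some of the $N_j$. Twisting by $\mathcal O(1)$ on a product with projective space reduces us to comparing top Chern classes.

We use MacPherson's graph construction. For $t\neq0$, the subbundle $\{(tv,\phi v)\}\subset P\oplus P'$ meets the zero section in $c_{\rm top}(P')[W]$. Its limit as $t\to0$ is an effective sum of cones, one of which is $0\oplus P'$. That cone contributes $c_{\rm top}(P)[W]$, and the others contribute classes $\succeq0$ by (2.1). ∎

**Lemma 2.2 (Bézout).** *Let $W$ be reduced and pure-dimensional, $G$ antinef, and $\zeta$ a nef line bundle. Let $Z$ be the zero scheme of a section $\sigma$ of $G\otimes\zeta$, and let $\mathsf N=C_{Z/W}\otimes\zeta^{-1}\subset G$. Then*
$$s(\mathsf N)\preceq(1-\zeta)^{-1}[W].$$
*The sum of the reduced irreducible components of $Z$ of codimension $k$ is $\preceq\zeta^k[W]$.*

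*Proof.* By additivity [Fu, Lemma 4.2], assume $W$ is integral. The case $\sigma=0$ is clear. Otherwise the blowup $\widetilde W$ along $Z$ embeds in $\mathbb P(G)$, with exceptional divisor $\mathbb P(\mathsf N)$ of class $\zeta-\xi$. By Lemma 2.1(a),
$$\xi^j[\mathbb P(\mathsf N)]=\xi^j(\zeta-\xi)[\widetilde W]\preceq\zeta^{j+1}[\widetilde W].$$
This gives the first claim. Each component of $Z$ is the support of a component of $\mathsf N$, whose Segre class begins with a positive integer multiple of that support. This gives the second. ∎

We also use that the Hodge bundle $\mathbb E$ and the cotangent lines $\mathbb L_j$ on $\overline M_{g,k}$ are nef. Aggarwal [Ag, Proposition 1.2] proved, for $k\geq1$, that
$$\int_{\overline M_{g,k}}\prod_j\psi_j^{b_j}\le\Big(\frac32\Big)^{k-1}\frac{(6g-5+2k)!!}{24^g\,g!\,\prod_j(2b_j+1)!!}.$$
Since $2^bb!\le(2b+1)!!\le2^b(b+1)!$ and $(3g+k)!\le2^{3g+k}g!\,(2g+k)!$, this gives
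$$\int_{\overline M_{g,k}}\prod_j\psi_j^{b_j}\le3^k\,\frac{(2g+k)!}{\prod_jb_j!}.\tag{2.2}$$

**Theorem A in degree zero.** Here $\mathcal K=\overline M_{g,n}\times X$, with virtual class the Euler class of $\mathbb E^\vee\boxtimes T_X(-\log D)$. This is a sum of at most $(g+1)^{\dim X}$ terms. Each is a product of $\dim X$ Chern classes of $\mathbb E$ and one of finitely many fixed classes on $X$.

To bound the resulting Hodge integral, add $g$ markings, each with one $\psi$ class. By the dilaton equation this multiplies it by at least $g!$. Evaluation at the new points is generically injective on $\mathbb E$, so Lemma 2.1(c) replaces each $c(\mathbb E)$ by $\prod_{j>n}(1+\psi_j)$. By (2.2), the original integral is at most $e^{O(g+n)}(3g+n)!/(g!\prod a_i!)$, as required.

From now on $d>0$. Put
$$w=2g-2+n+3d,$$
so that $g+n+d\le w\le3(g+n+d)$. The virtual dimension is $O(w)$, so we may assume $\sum a_i=O(w)$.

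## 3. Reduction to a positive integral

### 3.1. Choices depending only on the target

Replace $H$ by a multiple so that $L_0=H$ and $L_\mu=H(-D_\mu)$ are very ample. Let $V_\mu=H^0(L_\mu)^\vee$, and let $X^\sharp\to X$ be the $\mathbb G_m^{\ell+1}$-torsor of trivializations of the $L_\mu$. There is an equivariant closed embedding
$$(x,z):X^\sharp\hookrightarrow\prod_{\mu=0}^\ell(V_\mu\smallsetminus0)\times\mathbb A^\ell ,$$
where $z_\mu$ is the equation of $D_\mu$, a section of $L_0\otimes L_\mu^{-1}$.

Choose a tuple $F$ of torus-homogeneous generators for the ideal of the closure, of degrees at most $k_0\ge1$. Their weights define a bundle $\mathcal F$ on $X$, a sum of monomials in the $L_\mu^{\pm1}$.

Since $D$ has normal crossings, $z:X^\sharp\to\mathbb A^\ell$ is smooth. Its relative tangent bundle descends to a bundle $T$ on $X$. This is the kernel of the constant rank map $J=\partial F/\partial x:\bigoplus L_\mu\otimes V_\mu\to\mathcal F$, and there is an exact sequence
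$$0\to\mathcal O_X\to T\to T_X(-\log D)\to0.\tag{3.1}$$

Choose a surjection $\mathcal W=(H^{-k_1})^{\oplus r}\to T$ with $k_1\ge1$, and put $K=k_1+2$. Choose $q\ge2\dim X+3$ so that $H^q\otimes\mathcal F^\vee$ is a sum of ample line bundles.

### 3.2. The virtual class

Let $\mathfrak P$ be the smooth stack of $n$-pointed prestable curves of genus $g$ with line bundles $\Lambda_0,\dots,\Lambda_\ell$. Let $\mathfrak Q\to\mathfrak P$ parametrize sections $z_\mu$ of $\Lambda_0\otimes\Lambda_\mu^{-1}$ for $1\le\mu\le\ell$. Call a point of $\mathfrak Q$ *nondegenerate* if the curve is smooth and ${\rm div}(z_\mu)=\sum_ic_{i\mu}p_i$ for all $\mu$. Let $\mathfrak Q_{\mathbf c}$ be the reduced closure of this locus; it is pure-dimensional. Put
$$M=\overline M_{g,n}(X,\beta)\times_{\mathfrak Q}\mathfrak Q_{\mathbf c}.$$
This is a closed substack of $\overline M_{g,n}(X,\beta)$, and ${\rm ev}_i$ maps it to $D_{c_i}$. The map $M\to\mathfrak Q_{\mathbf c}$ has the usual obstruction theory $(R\pi_*f^*T)^\vee$ for spaces of sections [BF].

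The resulting class $[M]^{\rm vir}$ is the pushforward of $[\mathcal K]^{\rm vir}$. We recall why. Let $\mathcal A=[\mathbb A^\ell/\mathbb G_m^\ell]$. By [AW], the stack of prestable logarithmic maps to $\mathcal A$ is log smooth, so nondegenerate maps are dense in it. Moreover $[\mathcal K]^{\rm vir}$ is the virtual pullback of its fundamental class, by the obstruction theory of $T_X(-\log D)$.

For fixed $\mathbf c$, this stack is finite over the stack of ordinary maps to $\mathcal A$: apply the finiteness theorem of [AC, GS] to the universal curve over a chart of the latter. It is birational onto its image, and virtual pullback commutes with finite pushforward [Ma]. Finally, adding $\Lambda_0$ gives a smooth morphism of bases with tangent complex $R\pi_*\mathcal O[1]$. By (3.1) this does not change the virtual class.

Since $d>0$, we have $H^0(C,f^*\mathcal W)=0$ for every map in $M$. Hence $R\pi_*f^*T$ is represented by the complex of bundles $E_0\to E$, where
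$$E_0=R^1\pi_*f^*\ker(\mathcal W\to T),\qquad E=R^1\pi_*f^*\mathcal W=(P^\vee)^{\oplus r},\qquad P=\pi_*(\omega_\pi\otimes f^*H^{k_1}).$$
Let $\mathfrak C\subset[E/E_0]$ be the intrinsic normal cone of $M/\mathfrak Q_{\mathbf c}$, with cycle $\sum m_\alpha[\mathfrak C_\alpha]$. Let $\mathsf C_\alpha\subset E$ be the preimage of the component $\mathfrak C_\alpha$, and $M_\alpha\subset M$ its support. By [Fu, Example 4.1.8],
$$[M]^{\rm vir}=\sum_\alpha m_\alpha\{c(E)\cap s(\mathsf C_\alpha)\}_{\rm vdim}.\tag{3.2}$$

### 3.3. Positivity

Write $H_i={\rm ev}_i^*H$. The class $\psi_i+2H_i$ is nef. To see this, take a family over a complete curve, and consider the component of the generic fibre containing $p_i$. If it is contracted, it varies as a stable pointed curve and $\deg\psi_i\ge0$. Otherwise the first nonzero derivative of $f$ at $p_i$ is a section of $\mathbb L_i^k\otimes{\rm ev}_i^*T_X$, with $k\ge1$. Since $\Omega_X\otimes H^2$ is globally generated, $\deg(k\psi_i+2H_i)\ge0$, which suffices.

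**Lemma 3.1.** *Let $W$ be integral and proper over $M$. After replacing $W$ by a smooth projective generically finite cover, $P$ has a filtration by subbundles with the following property. On the complement $W^\circ$ of a divisor $\{\varsigma=0\}$, the bundle ${\rm gr}\,P$ has a smooth Nakano semipositive metric $h$ with*
$$\kappa^{-1}h_0\le h\le\kappa(1+|\chi|)h_0,\qquad\chi=\log\|\varsigma\|^2 .$$
*Here $h_0$ is a smooth metric over $W$, and the constant $\kappa$ may depend on $W$. Moreover, $P$ is nef on $M$.*

*Proof.* After a cover, the nodes of the generic fibre extend to sections with labelled branches. Normalizing along them gives families $\pi_v:C_v\to W$ of connected nodal curves with smooth generic fibres. Put $P_v=\pi_{v*}(\omega_{\pi_v}\otimes f^*H^{k_1})$. Taking residues gives an exact sequence
$$0\to\bigoplus_vP_v\to P\to\bigoplus_{\text{nodes }y}H_y^{k_1}\to\bigoplus_{v\text{ contracted}}H_v^{k_1}\to0,$$
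where subscripts denote pullback by evaluation. On each connected contracted subcurve, the last map is a constant matrix. Its kernel is therefore a sum of line bundles $H_y^{k_1}$, and these have smooth semipositive metrics.

Where $\pi_v$ is smooth, give $P_v$ the $L^2$ metric induced by the Fubini–Study metric of $H$. Berndtsson's theorem [Be, Theorem 1.2] says that for a smooth proper Kähler family and a semipositive line bundle $L$, the $L^2$ metric on $\pi_*(\omega_\pi\otimes L)$ is Nakano semipositive.

The lower bound for $h$ follows by integrating over compact pieces of the smooth locus of the fibres. For the upper bound, near a node $xy=t$ the integral of $|dx/x|^2$ is $O(1+|\log|t||)$. This is $O(1+|\chi|)$, since $t$ vanishes only where $\varsigma$ does.

Finally let $W$ be a curve. A quotient line bundle of ${\rm gr}\,P$, also after a finite base change, has a semipositive metric whose local weights are bounded above. The weights extend subharmonically, so the degree is nonnegative. Thus ${\rm gr}\,P$ and $P$ are nef. ∎

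**Lemma 3.2.** *In this situation, let $\Pi$ be a polynomial in the Chern forms of $h$, and $\Omega$ a smooth closed $(l,l)$-form on $W$. Then $\int_{W^\circ}\Pi\wedge\Omega$ converges absolutely to the corresponding cohomological intersection number.*

*Proof.* This is the comparison principle of pluripotential theory; we give the argument. Chern forms are polynomials in Segre forms, and Segre forms are fibre integrals of powers of the curvature of $\mathcal O(1)$ [Mo]. Passing to a fibre product of projective bundles, we may assume $\Pi=\bigwedge_j\theta_j$. Here $\theta_j\ge0$ is the curvature of a nef line bundle, for a metric whose weight differs from a smooth one by $O(\log(2+|\chi|))$.

Fix a Kähler form $\omega$ with $\pm dd^c\chi\le\omega$ on $W^\circ$. Taking real and imaginary parts and adding multiples of $\omega^l$, we may assume $\Omega$ is strongly positive. For $\epsilon>0$, nefness lets us write
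$$\theta_j+2\epsilon\omega=\vartheta_j+dd^c\varphi_j,$$
with $\vartheta_j\ge\epsilon\omega$ smooth on $W$ and $\varphi_j=o(|\chi|)$ at the boundary.

For smooth functions $u_j$ on $W^\circ$ with $\vartheta_j+dd^cu_j\ge0$, put
$$\mathsf m(u)=\int_{W^\circ}\bigwedge_j(\vartheta_j+dd^cu_j)\wedge\Omega .$$
If all $u_j-u'_j$ tend to $-\infty$ at the boundary, then $\mathsf m(u)\le\mathsf m(u')$. Indeed, the regularized maximum of $u_j+b$ and $u_j'$ equals $u_j'$ near the boundary, so by Stokes it has mass $\mathsf m(u')$. For a large constant $b$, it equals $u_j+b$ on any given compact set.

Therefore $\mathsf m(\epsilon\chi)\le\mathsf m(\varphi)\le\mathsf m(-\epsilon\chi)$. The outer terms are integrals of smooth closed forms on $W$, and both tend to the intersection number as $\epsilon\to0$. The middle term is finite and tends to $\int_{W^\circ}\Pi\wedge\Omega$. ∎

**Lemma 3.3.** *Let $W$ be integral and proper over $M$, and let $\Upsilon$ be a product of nef divisor classes on $W$. Then*
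$$\Big|\int_Wc_k(E^\vee)\,\Upsilon\prod_i{\rm ev}_i^*\gamma_i\Big|\le e^{O(n)}\prod_i\|\gamma_i\|\int_Wc_k(E^\vee)\,\Upsilon\prod_i(1-H_i)^{-1},$$
*with a constant independent of $W$, $k$ and $\Upsilon$.*

*Proof.* Pass to the cover of Lemma 3.1. By continuity, assume the factors of $\Upsilon$ are represented by Kähler forms. At the cost of $e^{O(n)}$, assume the $\gamma_i$ are harmonic forms of pure type and use sup norms. By Lemma 3.2, both integrals can be computed with forms on $W^\circ$.

Up to transposition, a Nakano semipositive curvature matrix has entries $i\sum_u\eta_{au}\wedge\bar\eta_{bu}$, with $(1,0)$-forms $\eta_{au}$. Its principal $k\times k$ minors equal $\frac{i^{k^2}}{k!}\sum\eta\wedge\bar\eta$, where $\eta$ runs over the forms $\sum_{\sigma\in\mathfrak S_k}{\rm sgn}(\sigma)\,\eta_{a_{\sigma(1)}u_1}\wedge\dots\wedge\eta_{a_{\sigma(k)}u_k}$. So the form $\Pi$ representing $c_k(E^\vee)\Upsilon$ is pointwise a sum of terms $i^{p^2}\eta\wedge\bar\eta$. Consequently
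$$(\eta,\eta')\mapsto\Pi\wedge i^{l^2}\eta\wedge\bar\eta'$$
is a semipositive Hermitian form on $(l,0)$-forms of the complementary degree.

At a point, expand each $\gamma_i$ in a unitary coframe for the Fubini–Study form $\omega_H$. Then $\prod{\rm ev}_i^*\gamma_i$ is a sum of at most $4^{n\dim X}$ terms $b\,\eta\wedge\bar\eta'$. Here $|b|\le\prod\|\gamma_i\|$, and $\eta,\eta'$ are products of pulled back coframe elements. Each $\Pi\wedge i^{l^2}\eta\wedge\bar\eta$ is at most the top degree part of $\Pi\wedge\prod_i(1-{\rm ev}_i^*\omega_H)^{-1}$. Apply Cauchy–Schwarz and integrate. ∎

Now expand $\psi_i^{a_i}=((\psi_i+2H_i)-2H_i)^{a_i}$, and absorb the powers of $H_i$ into $\gamma_i$. Only powers up to $\dim X$ occur, and the coefficients have total size $e^{O(w)}$. Apply (3.2) and Lemma 3.3 with $W=\widehat{\mathsf C}_\alpha$. Theorem A is reduced to the following statement.

**Proposition 3.4.** *Let $\max(0,a_i-\dim X)\le b_i\le a_i$, and put $\Theta=c(P)^r\prod_i(\psi_i+2H_i)^{b_i}(1-H_i)^{-1}$. Then*
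$$I:=\sum_\alpha m_\alpha\int\Theta\cap s(\mathsf C_\alpha)\le e^{O(w)}\frac{(2g+n)!}{\prod_ia_i!}.$$

## 4. A chart with equations of bounded degree

Introduce disjoint sets of new markings $B$, $A_0,\dots,A_\ell$ and $Y=Y_1\sqcup\dots\sqcup Y_q$, with
$$|B|=Kw,\qquad|A_\mu|=Kw+L_\mu\cdot\beta,\qquad|Y_b|=d.$$
Let $\Xi$ be their union and $m=|\Xi|=O(w)$. Let $S=\overline M_{g,n+m}$. We use the same letters for the corresponding divisors on the universal curve. Except inside $\Theta$, the symbol $\psi_j$ now denotes the class on $S$. Put
$$\Lambda_\mu=\mathcal O(A_\mu-B),$$
and write $\mathcal F$ also for the corresponding sum of monomials in the $\Lambda_\mu$.

For disjoint $A,A'\subset\Xi\smallsetminus Y$, restriction of $\mathcal O(A-A')$ to $A+Y$ has connecting map
$$\partial:\bigoplus_{a\in A}\mathbb L_a^\vee\oplus\mathcal O^{Y}\longrightarrow R^1\pi_*\mathcal O(-A'-Y).$$
After any base change, its kernel is the space of sections of $\mathcal O(A-A')$. We call a vector in the source a *vector of values*. Both bundles are antinef, since the dual of the target is an extension of a trivial bundle by $\mathbb E$.

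Applying this to $\bigoplus\Lambda_\mu\otimes V_\mu$ and to $\bigoplus_{\mu\ge1}\Lambda_0\otimes\Lambda_\mu^{-1}$ gives maps of antinef bundles
$$\partial^x:\mathbb V^x\to G^x,\qquad\partial^z:\mathbb V^z\to G^z.$$
Let $\mathbb P=\mathbb P(\mathbb V^x\oplus\mathbb V^z\oplus\mathcal O)$. It has dimension $O(w)$, and $\zeta=\mathcal O(1)$ is nef. Let $t$ be the section of $\zeta$ defining the divisor at infinity. We use it to trivialize $\zeta$ on the affine part.

Call a series in $\zeta$ and the $\psi_j$ *tame* if its coefficients are nonnegative and those in degrees at most $\dim\mathbb P$ have sum $e^{O(w)}$. A product of $O(w)$ factors $(1-\lambda)^{-1}$ is tame if each $\lambda$ is a linear form with nonnegative coefficients of sum $O(1)$. To see this, set every variable equal to a small constant. The letter $\mathcal R$ denotes a tame series, independent of $\alpha$, which may change from line to line.

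Let $S^\circ\subset S$ be the open set where $H^1(\mathcal O(A_\mu))=0$ for all $\mu$ and $H^0(\mathcal F(-Y))=0$. Forgetting $\Xi$ without stabilizing, while keeping the $\Lambda_\mu$, defines a map $S^\circ\to\mathfrak P$. This map is smooth. Indeed, both stacks are smooth over the stack of prestable curves, and moving $A_\mu$ gives every first order deformation of $\Lambda_\mu$. Put
$$\mathcal B=\mathfrak Q_{\mathbf c}\times_{\mathfrak P}S^\circ\subset\mathbb V^z,\qquad\mathcal Y=\mathcal B\times_S\mathbb V^x\subset\mathbb P,\qquad\mathcal U=M\times_{\mathfrak P}S^\circ .$$

The $\Lambda_\mu$ are canonically trivial along $Y$, so $G=G^x\oplus\mathcal F|_Y$ is antinef. Define a section of $G$ on $\mathcal Y$ by
$$\sigma(v)=\big(\partial^xv^x,\ (F(v(y)))_{y\in Y}\big).$$
The first equation says that $v^x$ comes from sections $x_\mu$ of $\Lambda_\mu\otimes V_\mu$. Since $H^0(\mathcal F(-Y))=0$, the second then says that $F(x,z)=0$ on the whole curve. This holds over any base scheme. Thus $\mathcal U$ is the open substack of the zero scheme of $\sigma$ where the $x_\mu$ vanish nowhere and define a stable $n$-pointed map of class $\beta$.

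Let $\mathsf N=C_{\mathcal U/\mathcal Y}\subset G$. By flat base change, $[\mathsf N/\mathbb V^x]=\mathfrak C\times_M\mathcal U$, where $\mathbb V^x$ acts through $d\sigma$. Hence $\mathsf N\to\mathfrak C$ is smooth. The preimage $\mathsf N_\alpha$ of $\mathfrak C_\alpha$ is therefore reduced, and $[\mathsf N]=\sum m_\alpha[\mathsf N_\alpha]$. Let $\overline{\mathsf N}_\alpha$ be its closure in the bundle $G$ over $\mathbb P$. Write $|c_i|=\sum_\mu c_{i\mu}$.

**Lemma 4.1.** $\displaystyle\sum_\alpha m_\alpha\,s(\overline{\mathsf N}_\alpha)\preceq\mathcal R\prod_{i=1}^n(1+|c_i|\psi_i)^{|c_i|}\cap[\mathbb P].$

*Proof.* Homogenizing with $t$ extends $\sigma$ to a section of $G\otimes\zeta^{k_0}$ on the closure $\overline{\mathcal Y}$. By Lemma 2.2, the left side is $\preceq(1-k_0\zeta)^{-1}[\overline{\mathcal Y}]$.

It remains to bound $\overline{\mathcal Y}$. On the locus $\partial^zv^z=0$ in $\mathbb P$ we have sections $z_\mu$ of $\Lambda_0\otimes\Lambda_\mu^{-1}\otimes\zeta$. Impose successively the vanishing of the $k$-th derivative of $z_\mu$ at $p_i$, for $0\le k<c_{i\mu}$. Each condition is a section of the nef line bundle $\mathbb L_i^k\otimes\zeta$.

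Intersect the final locus with the open set where $t\ne0$, the curve is smooth and lies in $S^\circ$, and all $z_\mu$ are nonzero. By counting degrees, the result is the nondegenerate locus of $\mathcal Y$, which is dense in $\mathcal Y$. So $\overline{\mathcal Y}$ is a union of irreducible components of the final locus. Applying the second part of Lemma 2.2 to each component at each step gives
$$[\overline{\mathcal Y}]\preceq(1-\zeta)^{-1}\prod_{i,\mu}\ \prod_{0\le k<c_{i\mu}}(1+\zeta+k\psi_i)\cap[\mathbb P].$$
Each factor $1+\zeta+k\psi_i$ is coefficientwise at most $(1+\zeta)(1+|c_i|\psi_i)$, and $\sum|c_i|=D\cdot\beta=O(w)$. ∎

Next we relate $\mathsf N_\alpha$ to $\mathsf C_\alpha$. At a closed point $u\in\mathcal U$ with map $f:C\to X$, the morphism
$$f^*\mathcal W(-\Xi)\to f^*T(-\Xi)\subset\bigoplus_\mu\mathcal O(-B-Y)\otimes V_\mu\tag{4.1}$$
induces $\phi_u:H^1(f^*\mathcal W(-\Xi))\to G^x_u\subset G_u$.

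**Lemma 4.2.** *As a set, $\phi_u^{-1}(\mathsf N_\alpha)$ is the preimage of $\mathsf C_\alpha$ under the surjection $H^1(f^*\mathcal W(-\Xi))\to E_u$.*

*Proof.* Choose an affine cover of $C$ in which each point of $\Xi$ lies in exactly one member. A Čech $1$-cocycle $o$ of $f^*T$ is then also a cocycle of $f^*T(-\Xi)$, so it defines a class $[o]\in G^x_u$. We claim that $o\mapsto([o],0)$ induces an injection
$$j:H^1(f^*T)\to G_u/d\sigma(\mathbb V^x_u).$$
Note that $d\sigma(v)=(\partial^xv,Jv|_Y)$. If $o$ is the coboundary of local sections of $f^*T$ with values $v$, then $([o],0)=d\sigma(v)$. So $j$ is well defined.

Conversely, suppose $([o],0)=d\sigma(v)$. Then $o$ is the coboundary of local sections $y_a$ of $\bigoplus\Lambda_\mu\otimes V_\mu$ with values $v$. The $Jy_a$ glue to a section of $\mathcal F(-Y)$, which must vanish. So the $y_a$ lie in $f^*T$, and $j$ is injective.

We use the description of obstruction theories by small extensions [BF, §§4, 6]. Each $\nu\in\mathsf N_u$ arises from an extension $R'\to R'/(\varepsilon)$ of Artin local rings, with $(\varepsilon)\cong\mathbb C$, and an $R'$-point of $\mathcal Y$ at $u$ on which $\sigma=\varepsilon\nu$. Up to sign, the obstruction theory sends $\nu$ to the obstruction $o(\nu)\in H^1(f^*T)$ to extending the map over the given $R'$-point of $\mathcal B$. The sign is irrelevant for cones.

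This obstruction is computed by choosing local extensions $x_a$ with $F(x_a,z)=0$ and taking $x_b-x_a=\varepsilon o_{ab}$. Replace the given $R'$-point of $\mathbb V^x$ by the values of the $x_a$. This changes $\nu$ by an element of $d\sigma(\mathbb V^x_u)$, and the new value of $\sigma$ is $\varepsilon([o],0)$. Hence $j(o(\nu))$ is the class of $\nu$.

The fibre of $\mathsf C_\alpha$ is the preimage of $o(\mathsf N_{\alpha,u})$ under $E_u\to H^1(f^*T)$. The composite of $H^1(f^*\mathcal W(-\Xi))\to H^1(f^*T)$ with $j$ is $\phi_u$ modulo $d\sigma(\mathbb V^x_u)$. Since $j$ is injective and $\mathsf N_\alpha$ is $\mathbb V^x$-invariant, the lemma follows. ∎

## 5. Comparing the two compactifications

For a component $C_v$ of the domain of a map in $M$, put
$$d_v=\deg_vf^*H,\qquad w_v=\deg_v\omega_C(\textstyle\sum p_i)+3d_v.$$
Then $\sum w_v=w$, and stability gives $w_v\ge\max(1,d_v,\deg_v\omega_C)$.

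Choose one map in each $M_\alpha$, and then general hyperplanes $h_1,\dots,h_q\in|H|$. No point of $X$ lies on more than $\dim X$ of them. Let $M^\circ\subset M$ be the open set where each $f^{-1}(h_b)$ consists of $d$ distinct smooth unmarked points, and these $q$ sets are disjoint. By Bertini, $M^\circ$ meets every $M_\alpha$.

Let $U\subset\mathcal U$ be the locally closed substack over $M^\circ$ where $f(Y_b)\subset h_b$ for all $b$, and $B$ has exactly $Kw_v$ points on each $C_v$. The last condition is open, since it says that a line bundle has multidegree zero.

A point of $U$ over $f\in M^\circ$ consists of the following data, with all marked points distinct and away from the nodes:

- an ordering of each $f^{-1}(h_b)$;
- the points $B$;
- for each $\mu$, a section of $f^*L_\mu(B)$ with simple zeros, and an ordering $A_\mu$ of its zeros.

On each component, $f^*L_\mu(B)$ has degree at least $3w_v\ge\deg_v\omega_C+2$. So it has vanishing $H^1$ and is globally generated, as one sees on the normalization after subtracting the preimages of the nodes and one further point.

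The bundle $f^*\mathcal F(-Y)$ is a sum of negative line bundles on each noncontracted component, and is trivial on the others. So it has no sections. Thus the data above automatically lie over $S^\circ$, and $U\to M^\circ$ is smooth and surjective. Its relative dimension is $\rho+\ell+1$, where $\rho=|B|+\sum_\mu(|A_\mu|-g)=O(w)$.

Let $U_\alpha$ be the preimage of $M_\alpha$ in $U$. Let $Z_\alpha$ be its closure in $\mathbb P\times_S\overline M_{g,n+m}(X,\beta)$, and $\tau:Z_\alpha\to M_\alpha$ the forgetful map.

**Lemma 5.1.** *The pointed domain curves over $Z_\alpha$ are stable, so their family is pulled back from $S$. The isomorphisms $f^*L_\mu\cong\Lambda_\mu$ over $U_\alpha$ extend to morphisms*
$$\iota_\mu:f^*L_\mu\to\Lambda_\mu\otimes\pi^*\zeta .$$

*Proof.* The equation of $h_b$ gives a section of $f^*H(-Y_b)$ with no zeros over $U_\alpha$. This section has no isolated zero in any fibre over $Z_\alpha$. Indeed, by Krull's theorem, a component of the zero locus through such a point would dominate a component of $Z_\alpha$.

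So a noncontracted component either maps into $h_b$, or meets it only at nodes and points of $Y_b$. In both cases $h_b$ contains the image of one of its special points. Since $q>2\dim X$, the component has at least three special points. Contracted components are stable because the map is stable.

The equation $\partial^xv^x=0$ holds on $Z_\alpha$. It gives maps $\Lambda_\mu^{-1}\otimes\pi^*\zeta^{-1}\to V_\mu\otimes\mathcal O$. These factor through the subbundle $f^*L_\mu^{-1}$ over $U_\alpha$, and hence everywhere. Dualize. ∎

Let $\Psi=\sum_{a\in\Xi\smallsetminus Y}\psi_a$ and $\Phi=\zeta^{\ell+1}\Psi^\rho/\rho!$. The polynomial $\Phi$ is tame, because $e^\Psi\le\prod_a(1-\psi_a)^{-1}$ coefficientwise.

**Lemma 5.2.** *The degree $\Delta_\alpha$ of $\Phi$ on a general fibre of $\tau$ is at least $m!\,e^{-O(w)}$.*

*Proof.* The fibre of $U_\alpha$ over a general map $f:C\to X$ is a $\mathbb G_m^{\ell+1}$-torsor over a $\rho$-dimensional variety $\Sigma\subset C^\Xi$. The closure of each orbit has $\zeta$-degree at least $1$. So $\Delta_\alpha\ge\int_{\overline\Sigma}\Psi^\rho/\rho!$, where the closure is taken in the fibre of $\overline M_{g,n+m}(X,\beta)$ over $f$.

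The pointed curve $(C,p_i,Y)$ is stable, and is constant on each component of $\Sigma$. Forget all points of $\Xi\smallsetminus Y$ except $a$. This shows that on $\overline\Sigma$ the class $\psi_a$ exceeds ${\rm pr}_a^*\,\omega_C(\sum p_i+Y)$ by an effective divisor. The bundle $\omega_C(\sum p_i+Y)$ has degree at least $w_v$ on $C_v$.

The group $\Gamma$ of permutations preserving each of $B,A_\mu,Y_b$ acts freely on $\Sigma$. The quotient injects into $\prod_{A,v}{\rm Sym}^{m_{A,v}}\widetilde C_v$. Here $A$ runs over $B,A_0,\dots,A_\ell$, the curve $\widetilde C_v$ is the normalization of $C_v$, and $m_{A,v}=|A\cap C_v|=O(w_v)$.

Let $\theta_{A,v}$ be the ample class of divisors containing a fixed point. On the closure of $\Sigma/\Gamma$, all monomials of degree $\rho$ in these classes have nonnegative integer degree. Some monomial $\prod\theta_{A,v}^{\rho_{A,v}}$ has positive degree, and necessarily $\rho_{A,v}\le m_{A,v}$. By Lemma 2.1(a),
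$$\Delta_\alpha\ge|\Gamma|\prod_{A,v}\frac{w_v^{\rho_{A,v}}}{\rho_{A,v}!}\ge|\Gamma|\prod_{A,v}\Big(\frac{w_v}{m_{A,v}}\Big)^{\rho_{A,v}}\ge|\Gamma|\,e^{-O(w)}.$$
Finally, $|\Gamma|\ge m!/(q+\ell+2)^m$. ∎

Let $\widetilde{\mathsf C}_\alpha\subset\tau^*E$ be the closure over $Z_\alpha$ of $\mathsf C_\alpha\times_MU$. The projection formula gives
$$\tau_*\big(\Phi\cap s(\widetilde{\mathsf C}_\alpha)\big)=\Delta_\alpha\,s(\mathsf C_\alpha).\tag{5.1}$$

Let $\mathsf N'_\alpha\subset G$ be the closure over $Z_\alpha$ of $\mathsf N_\alpha|_U$. Since $U\to M$ is smooth, this cone is reduced and pure-dimensional, and each of its components dominates a component of $Z_\alpha$. On $Z_\alpha$ put
$$E'=R^1\pi_*\big(f^*\mathcal W(-\Xi)\big)\otimes\zeta^{-1}.$$
Serre duality and residues give an exact sequence
$$0\to(\tau^*P\otimes\zeta)^{\oplus r}\to E'^\vee\to\bigoplus_{j\in\Xi}(H_j^{k_1}\otimes\zeta)^{\oplus r}\to0.\tag{5.2}$$
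Hence $E'$ is antinef.

**Lemma 5.3.** $s(\widetilde{\mathsf C}_\alpha)\preceq s(E')\cap s(\mathsf N'_\alpha)$.

*Proof.* Multiplication by $t$ gives a morphism $E'\to\tau^*E$, surjective over $U_\alpha$. Let $\mathsf C'\subset E'$ be the closure of the preimage of $\widetilde{\mathsf C}_\alpha|_{U_\alpha}$. It is reduced and pure-dimensional. Lemma 2.1(b), applied to each component, gives $s(\widetilde{\mathsf C}_\alpha)\preceq s(\mathsf C')$.

Using the $\iota_\mu$, the map (4.1) defines a morphism $\phi:E'\to G$ on all of $Z_\alpha$. Let $W$ be the completion of the cone $E'\oplus\mathsf N'_\alpha$. Consider the section $(y,\nu)\mapsto\phi(y)-\nu$ of $G\otimes\xi$ on $W$. By Lemma 4.2, the graph of $\phi$ identifies $\widehat{\mathsf C'}$ with a union of irreducible components of its zero locus, all of some codimension $k$. This identification preserves $\xi$.

Lemma 2.2 gives $[\widehat{\mathsf C'}]\preceq\xi^k[W]$. Multiply by $(1-\xi)^{-1}$ and push forward. We get $s(\mathsf C')\preceq s(E'\oplus\mathsf N'_\alpha)=s(E')\cap s(\mathsf N'_\alpha)$. ∎

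## 6. Proof of Proposition 3.4

By (5.1) and Lemma 5.3,
$$\Delta_\alpha\int\Theta\cap s(\mathsf C_\alpha)\le\int\Phi\cdot\tau^*\Theta\cdot s(E')\cap s(\mathsf N'_\alpha).\tag{6.1}$$

**Step 1: replace the integrand by classes from $\mathbb P$.** We apply Lemma 2.1 on each component of the completion of $\mathsf N'_\alpha$. The generic points of these components lie over $U_\alpha$. All factors in (6.1) are positive classes, so we may enlarge them one at a time.

First, the evaluation map $\tau^*P\to\bigoplus_{a\in B}\mathbb L_a\otimes H_a^{k_1}$ is injective over $U_\alpha$, because $Kw_v>\deg_v\omega_C+k_1d_v$. By Lemma 2.1(c) and (5.2), we may replace $c(\tau^*P)^r\,s(E')$ by
$$\prod_{j\in\Xi}(1-\psi_j-k_1H_j-\zeta)^{-3r}.$$

Second, for $i\le n$, the pullback of the cotangent line from $M$ maps to $\mathbb L_i$, isomorphically over $U_\alpha$. This uses the stability in Lemma 5.1. So in $(\psi_i+2H_i)^{b_i}$ we may replace the cotangent class of $M$ by that of $S$. Since $H_i^{\dim X+1}=0$, the result is coefficientwise at most
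$$3^{b_i}\,\psi_i^{a_i'}(1-\psi_i)^{-1}(1-H_i)^{-1},\qquad a_i'=\max(0,a_i-2\dim X).$$

Third, along any marking $j$, the bundle $\Lambda_0$ restricts to $\mathcal O$ or $\mathbb L_j^{\pm1}$. Restricting $\iota_0$ shows that $\zeta+\psi_j-H_j$ is effective plus nef. So we may replace every $H_j$ by $\zeta+\psi_j$.

Since $\Phi$ is tame and $\sum b_i=O(w)$, the right side of (6.1) is at most
$$\int\mathcal R\prod_i\psi_i^{a_i'}\cap s(\mathsf N'_\alpha).$$

**Step 2: remove the hyperplane conditions.** The cone $\mathsf N_\alpha|_U$ is open in the zero locus in $\overline{\mathsf N}_\alpha$ of the sections $h_b(x_0(y))$ of $\zeta$, for $y\in Y_b$. By Lemma 2.2, applied on the completion of $\overline{\mathsf N}_\alpha$, the pushforward of $s(\mathsf N'_\alpha)$ to $\mathbb P$ is $\preceq(1-\zeta)^{-1}s(\overline{\mathsf N}_\alpha)$.

Now sum over $\alpha$ with weights $m_\alpha$. Lemmas 5.2 and 4.1 give
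$$I\le\frac1{m!}\int_{\mathbb P}\mathcal R\prod_{i=1}^n\psi_i^{a'_i}(1+|c_i|\psi_i)^{|c_i|}.$$

**Step 3: integrate.** The pushforward to $S$ of a power of $\zeta$ is a homogeneous part of $s(\mathbb V^x\oplus\mathbb V^z)$. This Segre class is a product of $O(w)$ factors $(1-\psi_a)^{-1}$. So $\mathcal R$ pushes forward to a tame polynomial in the $\psi_j$. By (2.2) and $(a+k)!\ge a!\,k!$,
$$I\le e^{O(w)}\,\frac{(2g+n+m)!}{m!\,\prod_ia'_i!}\ \prod_i\sum_k\binom{|c_i|}{k}\frac{|c_i|^k}{k!}.$$
The last product is at most $(2e)^{D\cdot\beta}=e^{O(w)}$. Moreover,
$$\frac{(2g+n+m)!}{m!}\le2^{2g+n+m}(2g+n)!,\qquad\prod_i\frac{a_i!}{a'_i!}\le\prod_i(1+a_i)^{2\dim X}=e^{O(w)}.$$
Thus $I\le e^{O(w)}(2g+n)!/\prod a_i!$. This proves Proposition 3.4, and with it Theorem A. ∎
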